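# Generic soap films have finitely many types of singularities, independently of the codimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** This article asks which 2-dimensional minimal cones really occur as singularities of solutions of Plateau's problem in $\mathbb R^n$. These cones are classified only for $n=3$. As $n$ grows, almost orthogonal unions already give infinitely many topological types and arbitrarily large densities.

We prove that almost all of this complexity disappears when the area is given a generic smooth weight. Every tangent cone of every minimizer then has density, number of faces and linear span bounded by an absolute constant. So one finite list of topological types serves for all ambient dimensions and all Plateau problems. For $n\ge5$ the links are moreover connected, which excludes all the almost orthogonal unions.

The main step is a theorem on ordinary Almgren minimal cones: the density is bounded in terms of the number of Jacobi fields of sublinear growth, counted modulo translations, uniformly in $n$.

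## 1. Introduction

In this article we prove a generic regularity theorem for 2-dimensional minimal sets in arbitrary codimension. The motivation is the classification of their singularities.

The blow-up limits of an Almgren minimal set [Alm] are minimal cones [D1]. In $\mathbb R^3$, Taylor [T] showed that the only ones are the planes, the $\mathbb Y$ sets and the $\mathbb T$ sets. In higher codimension no list is known. Liang proved the minimality of the union of two almost orthogonal planes [L1] and of $Y\times Y$ [L2]. She then completed in [L3] a program which allows almost orthogonal unions of any of these cones. The resulting list is infinite. Further products, of higher dimension, appear in [HLZ].

One may ask instead which singularities survive a small change of the problem. For area-minimizing currents this question goes back to Hardt and Simon [HS] and Smale [Sm]. White [W] showed that 2-dimensional minimizers with integer or mod 2 coefficients are generically smooth. Soap films are not, since $\mathbb Y$ and $\mathbb T$ points can be forced by topology. As far as we know, the literature contains no generic restriction on their singularities in higher codimension.

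We minimize $J_h(E)=\int_Eh\,d\mathcal H^2$, where $h$ is a smooth positive weight, in any class of sets that is stable under deformations (a *Plateau class*). The *index* of a minimal cone is the number of its independent homogeneous Jacobi fields of degree in $[0,1)$, modulo translations. Precise definitions are in Section 2.

**Theorem 1.1.** *There is an absolute constant $N_0$ with the following property. Let $n\ge3$, let $U\subset\mathbb R^n$ be bounded and open, and let $\mathcal F$ be a Plateau class in $U$. Then for $h$ in a residual set of smooth weights, every minimizer of $J_h$ in $\mathcal F$ has a unique blow-up limit $K$ at each point of its support in $U$, and:*

*$1^\circ$ $K$ has index $0$;*

*$2^\circ$ the density of $K$, its number of faces and the dimension of its linear span are at most $N_0$;*

*$3^\circ$ if $n\ge5$, the link of $K$ is connected.*

*As $n$, $U$ and $\mathcal F$ vary, these cones have only finitely many homeomorphism types and finitely many densities.*

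Part $2^\circ$ comes from the next theorem, which involves no weights.

**Theorem 1.2.** *There is an absolute constant $A$ such that every 2-dimensional minimal cone of index $k$, in any $\mathbb R^n$, has density at most $(k+2)^{A(k+2)}$.*

Two earlier works are close to ours. Carlotto, Li and Wang [CLW1, CLW2] relate the persistence of isolated singularities of stationary varifolds to the same index, which they call the effective index. Their links are smooth, so triple junctions are excluded. Colding and Minicozzi [CM] bound the entropy and codimension of generic closed self-shrinking surfaces in terms of the genus. From them we borrow the idea of testing stability on a function times a translation. No genus is available here, and we use Almgren minimality in its place.

**Remark 1.3.** $1^\circ$ We do not identify the finite list, and the constant $N_0$ is enormous. For fixed $n$ a density bound is classical, so the content of $2^\circ$ is its independence of $n$.

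$2^\circ$ For $n\ge5$, the only cones of [L3] not excluded by Theorem 1.1 are the plane, $\mathbb Y$, $\mathbb T$ and $Y\times Y$. We expect that only the first three occur generically, but we do not prove it.

The article is organized as follows.

Section 2 contains the definitions and the known results that we use.

In Section 3 we prove two facts on links of minimal cones. Most of the length lies in edges that are not much longer than their neighbors, and a long link cannot stay close to a subspace of small dimension.

In Section 4 we deduce Theorem 1.2. Linear deformations have zero second variation on average, but they destroy the $120^\circ$ angles, and restoring the angles gains length.

In Section 5 we compare films near a cone. In Section 6 we prove Theorem 1.1. If a singularity of positive index persisted, a suitable small change of weight would move the film towards larger weight, which is impossible for a minimizer.

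## 2. Definitions and preliminaries

**Some useful notation**

$B(x,r)$ is the open ball, and $B=B(0,1)$.

$\theta_E(p,r)=\mathcal H^2(E\cap B(p,r))/\pi r^2$, and $\theta_E(p)$ is its limit as $r\to0$. For a cone $K$ we write $\Theta(K)=\theta_K(0)$.

$E_k\to E$ means that $\mathcal H^2\llcorner E_k$ converges weakly to $\mathcal H^2\llcorner E$.

A relatively closed set $E$ is *reduced* if it is the support of $\mathcal H^2\llcorner E$.

$a^\perp$ is the component of the vector $a$ normal to the surface under consideration.

### 2.1 Minimal sets and weights

A *deformation* in an open set $U$ is the final map $\varphi_1$ of a continuous family $\varphi_t:U\to U$ with $\varphi_0=\mathrm{id}$ and $\varphi_1$ Lipschitz, such that the points that move, and their images, stay in a compact subset of $U$. A closed set $E\subset\mathbb R^n$ of locally finite $\mathcal H^2$ measure is *minimal* if $\mathcal H^2(E\setminus\varphi(E))\le\mathcal H^2(\varphi(E)\setminus E)$ for all deformations $\varphi$. A *minimal cone* is a nonempty reduced minimal set which is a cone centered at $0$.

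**Definition 2.1.** Let $U$ be bounded and open. A *Plateau class* is a nonempty family $\mathcal F$ of relatively closed subsets of $U$ with finite $\mathcal H^2$ measure, stable under deformations in $U$. The *weights* are the elements of the Baire space
$$\mathcal W=\{h\in C^\infty(\mathbb R^n):h>0\text{ on }\bar U\}.$$
We set $m(h)=\inf_{\mathcal F}J_h$. A *minimizer* is a set of $\mathcal F$ that attains this infimum.

The usual homological and linking conditions define Plateau classes. See [DDG] for existence results, which we shall not need.

The function $m$ is concave and continuous. Let $\partial m(h)$ be the set of Radon measures $\mu$ on $\bar U$ such that
$$\int h\,d\mu=m(h),\qquad \int h'\,d\mu\ge m(h')\quad\text{for all }h'\in\mathcal W. \tag{2.1}$$
Let $\mathcal M$ be the closure of the set of pairs $(h,\mathcal H^2\llcorner E)$, where $E$ is a minimizer for $h$. Every $(h,\mu)\in\mathcal M$ satisfies (2.1). The masses in (2.1) are locally bounded in $h$, so along a convergent sequence of weights the measures subconverge.

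**Definition 2.2.** If $(h,\mu)\in\mathcal M$, we call $U\cap\operatorname{spt}\mu$ a *film* for $h$.

### 2.2 Regularity results

**Theorem 2.3** ([D1, Proposition 14.1]). *The link $\Gamma=K\cap\partial B$ of a minimal cone is a finite union of great circles and arcs of great circles. They meet only at the endpoints of the arcs, where exactly three arcs make angles of $120^\circ$.*

We call the arcs *edges* and their endpoints *vertices*. The cones over the edges and circles are the *faces*. A minimal cone that is neither a plane nor a $\mathbb Y$ set has density larger than $3/2$ and is invariant under no translation [D1, Section 14].

**Theorem 2.4.** *Films have the following properties, with a constant $\kappa$ that is locally uniform in the weight and in the point of $U$.*

*$1^\circ$ The film $E$ of $(h,\mu)\in\mathcal M$ is rectifiable and stationary for $J_h$, and $\mu\llcorner U=\mathcal H^2\llcorner E$. A deformation in a small ball of radius $r$ decreases its area by at most $\kappa r^3$.*

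*$2^\circ$ For $r'<r$,*
$$\int_{E\cap B(p,r)\setminus B(p,r')}\frac{|(x-p)^\perp|^2}{|x-p|^4}\le\pi\big(e^{\kappa r}\theta_E(p,r)-e^{\kappa r'}\theta_E(p,r')\big).$$
*Hence $\theta_E(p)$ is upper semicontinuous in $(h,\mu,p)$.*

*$3^\circ$ If $E_k$ are the films of a convergent sequence in $\mathcal M$, $p_k\to p\in U$ and $r_k\to0$, then $r_k^{-1}(E_k-p_k)$ subconverges to a minimal set. A reduced minimal set with constant positive density ratio at $0$ is a minimal cone. The minimal cones in $\mathbb R^n$ with a given density bound form a compact family.*

*$4^\circ$ Near a point of density $1$, a film is a smooth surface. Near a point of density $3/2$, it consists of three surfaces, smooth up to a common boundary curve where they meet at $120^\circ$. When films, rescaled films or minimal cones converge, the sheets and curves converge in $C^1$ near such points of the limit.*

Minimizers of $J_h$ are almost minimal with a linear gauge. So the statements on limits come from [D1, Sections 3, 4 and 6], and stationarity and monotonicity from [All]. For $4^\circ$ see [All, S2, D2, CES], and [Kr] for smoothness up to the curve.

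### 2.3 The index of a minimal cone

Let $K$ be a minimal cone with link $\Gamma$. Following [CES], a field $u$ on $\Gamma$ that is normal to each face is *compatible* if, at each vertex, its three values are the normal components of one vector. Let $X$ be the space of compatible fields that are $H^1$ on each edge and circle. On $X$, the form $\int_\Gamma|u'|^2$ has discrete spectrum with respect to $L^2(\Gamma)$. An eigenfield with eigenvalue $\lambda$ extends to a Jacobi field homogeneous of degree $\sqrt\lambda$. The translations $a^\perp$, $a\in\mathbb R^n$, have eigenvalue $0$.

**Definition 2.5.** The *index* of $K$ is the number of eigenvalues less than $1$, minus $\dim\{a^\perp:a\in\mathbb R^n\}$.

The first number is the Morse index of the second variation of length,
$$Q(u)=\int_\Gamma|u'|^2-|u|^2.$$

Planes have index $0$, and so do $\mathbb Y$ sets. Indeed, for a $\mathbb Y$ set the problem splits into Dirichlet and Neumann problems on $[0,\pi]$, and the constant modes are the translations.

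## 3. The geometry of a link

In Sections 3 and 4, $K\subset\mathbb R^n$ is a minimal cone, $n\ge3$, and $L=\mathcal H^1(\Gamma)=2\pi\Theta(K)$. We write $\ell_e$ for the length of the edge $e$, and $\ell_v$ for the length of the shortest edge at the vertex $v$. No constant depends on $n$ or $K$. Set
$$\rho_0=10^{-4},\qquad\alpha=10^{-3}.$$

### 3.1 Competitors

Let $\Gamma'\subset\Gamma$ be a finite union of closed arcs, and let $\partial\Gamma'$ be its boundary in $\Gamma$.

**Lemma 3.1.** *Suppose that the inclusion of $\Gamma'$ is Lipschitz homotopic, within a set $D\subset\bar B$ and with $\partial\Gamma'$ fixed, to a map into a set $S$. Then*
$$\mathcal H^1(\Gamma')\le\mathcal H^1(S)+2\mathcal H^2(D).$$

**Proof.** Extend the homotopy $H_s$ to $\Gamma$ by the identity. For $x\in\Gamma$, set $\varphi(rx)=H_{2-2r}(x)$ if $\frac12\le r\le1$, and $\varphi(rx)=2rH_1(x)$ if $r\le\frac12$. Extend $\varphi$ to a Lipschitz map that sends $\bar B$ to itself and is the identity outside $B$. This is a deformation.

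The cone from $0$ over a rectifiable subset of $\bar B$ has area at most half the length of that subset. So minimality gives
$$\tfrac12L\le\mathcal H^2(D)+\tfrac12\big(L-\mathcal H^1(\Gamma')+\mathcal H^1(S)\big).\qquad\Box$$

The lemma also applies to a homotopy that moves $\partial\Gamma'$, provided we add the tracks of these points to $S$. It suffices to stretch the ends of the arcs along the tracks.

**Lemma 3.2.** *Let $q\in\Gamma$, $\rho\le\rho_0$ and $\Gamma'\subset\bar B(q,\rho)$. Then*
$$(1-\rho)\mathcal H^1(\Gamma')\le\sum_{x\in\partial\Gamma'}|x-q|.$$
*If $j\ge4$ points of $\partial\Gamma'$ lie on $\partial B(q,\rho)$, one may subtract $j\rho/700$ from the right-hand side.*

**Proof.** Contract $\Gamma'$ linearly to $q$. The swept area is at most $\frac\rho2\mathcal H^1(\Gamma')$, and the tracks are the segments $[x,q]$. This gives the first inequality.

Among any four unit vectors, two have scalar product at least $-1/3$. Hence the $j$ points contain at least $j/5$ disjoint pairs $x,x'$ seen from $q$ under an angle at most $\arccos(-1/3)$. For each pair, let $z$ be the point of the bisector at distance $\rho/10$ from $q$. Within the triangle $qxx'$, move the two tracks onto $[x,z]\cup[x',z]\cup[z,q]$. This set has length at most
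$$\rho\Big(0.1+2\sqrt{1.01-0.2/\sqrt3}\Big)<1.9917\rho,$$
and twice the area of the triangle is at most $\rho^2$. Each pair thus saves more than $0.008\rho$ in Lemma 3.1. $\Box$

### 3.2 Most edges are balanced

For $q\in\Gamma$, set $M(q,\rho)=\mathcal H^1(\Gamma\cap\bar B(q,\rho))$ and $\vartheta(q,\rho)=M(q,\rho)/\rho$.

**Proposition 3.3.** *Let $\rho\le\rho_0$.*

*$1^\circ$ If $\vartheta(q,\rho')\ge3.1$ and $\rho'\le\rho$, then $\vartheta(q,\rho)\ge(\rho/\rho')^\alpha\vartheta(q,\rho')$.*

*$2^\circ$ If $v$ is a vertex and $4\ell_v\le\rho$, then $\vartheta(v,\rho)\ge(\rho/\ell_v)^\alpha$.*

*$3^\circ$ At most three edges of length at least $3\rho$ have an endpoint in $\bar B(q,10^{-4}\rho)$.*

**Proof.** $1^\circ$ The function $M=M(q,\cdot)$ is absolutely continuous on $(0,\rho_0]$. For almost every $\rho$, the number $j$ of points of $\Gamma\cap\partial B(q,\rho)$ is at most $M'(\rho)$. Apply Lemma 3.2 to $\Gamma\cap\bar B(q,\rho)$. If $j\le3$ we get $\vartheta<3.1$. If $j\ge4$ we get $(1+\alpha)M\le j\rho\le\rho M'$. So $\rho\vartheta'\ge\alpha\vartheta$ almost everywhere on $\{\vartheta\ge3.1\}$, and $1^\circ$ follows.

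$2^\circ$ Start from the shortest edge at $v$. As long as the current edge has a neighbor of less than half its length, pass to that neighbor. We end at an edge of length $\ell\le\ell_v$ whose four neighbors have length at least $\ell/2$. Its midpoint $q$ satisfies $|q-v|\le2\ell_v$.

This edge and the initial arcs of length $\ell/2$ of its neighbors lie in $B(q,0.9\ell)$, because $\sqrt3/2<0.9$. Hence $\vartheta(q,0.9\ell)\ge10/3$. We conclude by $1^\circ$ and $M(v,\rho)\ge M(q,\rho/2)$.

$3^\circ$ Suppose there are four such edges. Follow each from that endpoint to its first exit from $B(q,\rho)$, and let $\Gamma'$ be the union of these arcs. Lemma 3.2 gives $4(1-10^{-4})^2\le4+4\cdot10^{-4}-4/700$, which is false. $\Box$

Call an edge $e$ *$\Lambda$-balanced* if $\ell_e\le\Lambda\ell_v$ at both of its endpoints $v$.

**Proposition 3.4.** *There is an absolute constant $\Lambda\ge10$ such that the edges that are not $\Lambda$-balanced have total length at most $\frac12 10^{-5}L$.*

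**Proof.** For each unbalanced edge $e$, choose an endpoint $v_e$ with $\ell_{v_e}<\ell_e/\Lambda$. Say that $e$ has generation $j$ if $2^{-j}\le\ell_e<2^{1-j}$. Put $r_j=10^{-9}2^{-j}$ and $B_e=\bar B(v_e,r_j)$. By Proposition 3.3, $3^\circ$, a point of $\Gamma$ lies in at most three balls of each generation. By $2^\circ$,
$$M(v_e,r_j/2)\ge Rr_j,\qquad R=\tfrac12\big(\Lambda/(4\cdot10^9)\big)^\alpha .$$
We take $\Lambda$ so large that $R\ge8$. For $y\in\Gamma$, define
$$\omega_e(y)=\int_{r_j/2}^{r_j}\frac{\mathbf 1_{\{|y-v_e|\le t\}}}{M(v_e,t)}\,dt .$$
Then $\omega_e$ is supported in $B_e$, $\omega_e\le1/R$, and
$$\int_\Gamma\omega_e=r_j/2\ge\ell_e/(4\cdot10^9). \tag{3.1}$$

Fix $y$, and let $j_0$ be the largest generation of a ball that contains it. Then $\vartheta(y,2r_{j_0})\ge4$. Let $e$ have generation $j=j_0-i$ with $i\ge2$, and put $\sigma=2^{-\alpha i/3}$. By Proposition 3.3, $1^\circ$,
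$$M(y,\sigma r_j)\ge4\sigma r_j(\sigma2^{i-1})^\alpha\ge r_j/\sigma .$$
Hence $M(v_e,t)\ge r_j/\sigma$ when $t\ge|y-v_e|+\sigma r_j$. The other values of $t$ contribute at most $\sigma/R$ to $\omega_e(y)$. So $\omega_e(y)\le2\sigma$, and
$$\sum_e\omega_e(y)\le3\sum_{i\ge0}\min\big(1/R,\,2^{1-\alpha i/3}\big).$$
The right-hand side tends to $0$ as $\Lambda\to\infty$. Integrate over $\Gamma$ and use (3.1). $\Box$

From now on, "balanced" refers to this $\Lambda$.

### 3.3 A long link spreads in many directions

**Proposition 3.5.** *Let $d\ge1$ and let $V$ be a subspace of dimension at most $d$. If $L\ge2(401d)^d$, then*
$$\int_\Gamma\operatorname{dist}(x,V)^2\ge10^{-5}L.$$

**Proof.** Suppose not, and set $g=\operatorname{dist}(\cdot,V)$. Then $\Gamma\cap\{g>1/20\}$ has length at most $0.004L$. By the coarea inequality, some $\delta\in(1/20,1/10)$ satisfies $\#(\Gamma\cap\{g=\delta\})\le0.08L$. Let $\Gamma'=\Gamma\cap\{g\le\delta\}$, and let $\phi:\Gamma'\to V$ be the orthogonal projection. The linear homotopy to $\phi$ sweeps an area at most $L/10$.

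We now push $\phi$ onto a grid, in the manner of Federer and Fleming. Cut $V$ into cubes of side $\varepsilon=1/(100d)$. By averaging over translations of the grid, we may assume that $\phi$ crosses the walls transversally, one at a time, away from vertices and endpoints, and at most $\sqrt d\,L/\varepsilon$ times.

Let $\phi^*(x)$ be the center of the cube containing $\phi(x)$, except on a very short interval around each crossing, where $\phi^*$ runs along the segment between the two centers. Then $\phi^*$ has length at most $\sqrt d\,L$, and $|\phi^*-\phi|\le2\sqrt d\,\varepsilon$. So the linear homotopy from $\phi$ to $\phi^*$ sweeps an area at most $2d\varepsilon L=L/50$. The image of $\phi^*$ lies in a grid of total length at most $(401d)^d$.

Compose these homotopies with the nearest point projection onto $\bar B$. The track of each point of $\partial\Gamma'$ has length at most $0.12$. Lemma 3.1 gives
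$$0.996L\le(401d)^d+0.01L+0.24L,$$
a contradiction. $\Box$

## 4. The index bounds the density

Let $k$ be the index of $K$, and put $\sigma=1/(2\Lambda)$. We first dispose of the very long edges.

**Lemma 4.1.** *The circles of $\Gamma$ and the balanced edges of length at least $\pi-\sigma$ have total length at most $12\pi(k+3)$.*

**Proof.** Let $e$ be such an edge, with endpoint $v$. Then $\ell_v\ge3/\Lambda$. On the subarc of $e$ of length $\pi-\sigma$ that ends at $v$, let $\zeta=\sin s$, where $s$ is arclength. On the other two edges at $v$, let $\zeta$ decrease linearly from $\sin\sigma$ to $0$ over a length $\ell_v/2$. Set $\zeta=0$ elsewhere. For every unit vector $a$ normal to the face of $e$,
$$Q(\zeta a^\perp)\le-\sin\sigma\cos\sigma+4\sin^2\sigma/\ell_v<0.$$
This gives $n-2$ negative directions.

At least a fifth of these edges can be chosen pairwise nonadjacent, and then the supports do not overlap. Each circle also carries $n-2$ negative directions. Since $Q$ has Morse index at most $n+k\le(n-2)(k+3)$, there are at most $5(k+3)$ such edges and at most $k+3$ circles. $\Box$

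At a vertex $v$, let $t_e$ be the unit tangent to the edge $e$ pointing away from $v$. We have $\sum_{e\ni v}t_e=0$, and $x''=-x$ on each edge and circle. So every linear function $l$ satisfies
$$\int_\Gamma l=0,\qquad\int_\Gamma(l')^2=\int_\Gamma l^2. \tag{4.1}$$
Choose an orthonormal basis $b_1,\dots,b_n$ whose coordinate functions $x_i$ are orthogonal in $L^2(\Gamma)$. Given an integer $d\ge1$, set
$$I=\Big\{i:\int_\Gamma x_i^2\le L/d\Big\}.$$
At most $d$ indices lie outside $I$.

**Proposition 4.2.** *We have*
$$\sum_v\ell_v\sum_{e\ni v}\sum_{i\in I}\langle t_e,b_i\rangle^2\le70(k+4)L/d.$$

**Proof.** For $i\in I$ and $1\le j\le n$, let $U_{ij}=x_i\,b_j^\perp\in X$. Since $\sum_j|b_j^\perp|^2=n-2$, (4.1) gives
$$\sum_jQ(U_{ij})=0. \tag{4.2}$$
Let $P$ be the $L^2$ projection onto the span of the eigenfields with eigenvalue less than $1$. Then $Q(u)+\|Pu\|^2\ge0$ on $X$.

We claim that
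$$\sum_{i,j}\|PU_{ij}\|^2\le(k+4)L/d. \tag{4.3}$$
For any $\psi\in L^2(\Gamma;\mathbb R^n)$, Bessel's inequality gives
$$\sum_{i,j}\Big(\int x_i\psi_j\Big)^2\le\frac Ld\|\psi\|^2.$$
So each member of an orthonormal basis of the range of $P$ contributes at most $L/d$ to (4.3).

Translations contribute less. Let $\pi_x$ be the projection onto the plane of the face at $x$. The matrix $\int_\Gamma\pi_x$ has trace $2L$. Take an orthonormal basis of eigenvectors $a$, with eigenvalues $p_a$. The fields $a^\perp$ are orthogonal, with $\|a^\perp\|^2=L-p_a$ and $\|\pi_xa\|^2=p_a$. By (4.1), $\int x_i\,a^\perp=-\int x_i\,\pi_xa$. So the contribution of $a^\perp/\|a^\perp\|$, when $a^\perp\neq0$, is at most
$$\frac Ld\min\Big(1,\frac{p_a}{L-p_a}\Big)\le\frac{2p_a}d .$$
These add up to at most $4L/d$, which proves (4.3).

Next we move the vertices. Let $W\in X$ take the values $z_v^\perp$ at the vertex $v$. Since $U_{ij}''=-U_{ij}$, integration by parts gives
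$$Q(U_{ij},W)=\sum_v\langle F^v_{ij},z_v\rangle,\qquad F^v_{ij}=\sum_{e\ni v}\langle t_e,b_i\rangle\langle t_e,b_j\rangle\,t_e .$$
The relations $\langle t_e,t_{e'}\rangle=-\frac12$ and $\sum t_e=0$ yield
$$\sum_j|F^v_{ij}|^2=\frac34\sum_{e\ni v}\langle t_e,b_i\rangle^2. \tag{4.4}$$

Let $\zeta_v$ equal $1$ at $v$ and decrease linearly to $0$ over a length $\ell_v/2$ on the three edges. These functions have nonoverlapping supports. Since $\ell_v<2\pi$, we have $\int(\zeta_v')^2+\zeta_v^2\le26/\ell_v$. Set
$$W_{ij}=\sum_v\frac{\ell_v}{26}\,\zeta_v\,(F^v_{ij})^\perp.$$
Then
$$
\begin{aligned}
0&\le Q(U_{ij}-W_{ij})+\|P(U_{ij}-W_{ij})\|^2\\
&\le Q(U_{ij})+2\|PU_{ij}\|^2-2Q(U_{ij},W_{ij})+\|W_{ij}'\|^2+\|W_{ij}\|^2\\
&\le Q(U_{ij})+2\|PU_{ij}\|^2-\frac1{26}\sum_v\ell_v|F^v_{ij}|^2 .
\end{aligned}
$$
Sum over $i,j$ and use (4.2)–(4.4). $\Box$

**Proof of Theorem 1.2.** On an edge of length $\ell\le\pi-\sigma$,
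$$x'(s)=\frac{\sin(\ell-s)\,x'(0)+\sin s\;x'(\ell)}{\sin\ell},$$
and both coefficients lie in $[0,1/\sin\sigma]$. If the edge is balanced, then $\ell\le\Lambda\ell_v$ at both ends. By Proposition 4.2, the integral of $\sum_{i\in I}(x_i')^2$ over all balanced edges of length at most $\pi-\sigma$ is at most $A_1(k+4)L/d$, where $A_1=140\Lambda/\sin^2\sigma$.

Take $d=\lceil4\cdot10^5A_1(k+4)\rceil$, and suppose that $L\ge2(401d)^d$. Apply Proposition 3.5 to the span of the $b_i$, $i\notin I$. With (4.1), Proposition 3.4 and Lemma 4.1, we get
$$10^{-5}L\le\int_\Gamma\sum_{i\in I}(x_i')^2\le\tfrac12 10^{-5}L+12\pi(k+3)+\tfrac14 10^{-5}L .$$
So in all cases $L\le\max\{2(401d)^d,\ 48\pi\cdot10^5(k+3)\}$. $\Box$

**Corollary 4.3.** *The minimal cones of index $0$ satisfy $2^\circ$ and $3^\circ$ of Theorem 1.1.*

**Proof.** By Theorem 1.2, $L$ has an absolute upper bound. By Proposition 3.3, $2^\circ$, with $\rho=\rho_0$, the edge lengths then have an absolute lower bound. This bounds the number of faces, and hence the span.

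If $\Gamma$ is disconnected, two components can be translated independently. This gives at least $2(n-2)$ eigenfields with eigenvalue $0$, so the index is at least $n-4$. $\Box$

## 5. Films near a minimal cone

From now on $n$ is fixed, and constants may depend on the cones considered.

### 5.1 Graphs

Let $K$ be a minimal cone. Near the ray through a vertex $v$, the three faces are parametrized by
$$x_e(r,y)=r(\cos y\;v+\sin y\;t_e),\qquad0\le y\le y_0.$$
We take $y_0$ so small that these neighborhoods are disjoint away from $0$. Fix a smooth function $\zeta$ supported in $[0,y_0)$ with $\zeta(0)=1$. To a normal field $u$ on $K$, compatible along each ray, we associate
$$\bar u=u+\tau_et_e,\qquad\tau_e(r,y)=\tfrac23\zeta(y)\sum_{e'\ni v}\langle u(x_{e'}(r,y)),t_e\rangle. \tag{5.1}$$
Away from these neighborhoods, $\bar u=u$. A similar reflection device is used in [KNS].

If $u=z^\perp$ at $rv$, with $z\perp v$, then $\bar u=z$ on all three faces. So $\bar u$ is continuous. The map $u\mapsto\bar u$ commutes with multiplication by radial functions, and it is bounded in the scale-invariant $L^2$, $H^1$ and $C^1$ norms on annuli.

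Write $|u|_1=|\nabla u|+|u|/|x|$. A set is an *$\eta$-graph* over a region of $K$ if it is parametrized there by $x+\bar u(x)$, with $u$ of class $C^1$ on each face and $|u|_1\le\eta$.

A set whose sheets and curves are $C^1$ close to those of $K$ in an annulus is such a graph over a slightly smaller annulus. Indeed, write its sheets as parts of graphs of $C^1$ small functions $g_e$ over the planes of the faces. Solve
$$\tau_e=\tfrac23\zeta\sum_{e'}\langle g_{e'}(x_{e'}+\tau_{e'}t_{e'}),t_e\rangle$$
by the contraction principle, and put
$$u(x_e)=g_e(x_e+\tau_et_e). \tag{5.2}$$
If the triple curve passes through $rv+z$ with $z\perp v$, the solution at $y=0$ is $\tau_e=\langle z,t_e\rangle$. So $u$ is compatible, and each face parametrizes exactly its sheet. The field $u$ is unique, so these representations agree on overlapping annuli.

Let $\mathcal A_h(u)$ be the weighted area of the graph of $u$. For a film with weight $h$, Theorem 2.4 gives $\delta\mathcal A_h(u)[\xi]=0$ for all compactly supported compatible $H^1$ fields $\xi$.

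The quadratic part of the Jacobian of $x+\bar u$ is $\frac12|\nabla u|^2+\det\nabla(\tau_et_e)$. The determinant vanishes because $t_e$ is a constant vector. Set $\mathcal B(w,\xi)=\int_K\nabla w\cdot\nabla\xi$. If $h(0)=1$, $|u|_1,|u'|_1\le\eta$, $w=u'-u$, and $\xi$ is supported in $B(0,\eta)$, we obtain
$$\big|\delta\mathcal A_h(u')[\xi]-\delta\mathcal A_h(u)[\xi]-\mathcal B(w,\xi)\big|\le C\eta\int_K|\bar w|_1|\bar\xi|_1 . \tag{5.3}$$
Here $C$ depends only on $K$ and on a $C^2$ bound for $h$.

### 5.2 Uniform convergence to the tangent cone

We do not assume David's full length condition [D2]. Instead we use a Łojasiewicz inequality, following the scheme of Simon [S1] in the epiperimetric form of [ESV].

Let $\gamma:\Gamma\to\partial B$ be continuous, piecewise $C^1$, and $C^1$ close to the inclusion. Let $\operatorname{Len}\gamma$ be its length. Let $\delta(\gamma)$ be the norm of the first variation of length, acting on the fields $V\in H^1(\Gamma;\mathbb R^n)$ with $V\perp\gamma$.

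**Lemma 5.1.** *There are $C$ and $\beta\in(0,1)$, depending on $K$, such that*
$$|\operatorname{Len}\gamma-2\pi\Theta(K)|\le C\delta(\gamma)^{1+\beta}.$$

**Proof.** Cut $\Gamma$ at finitely many nodes, including the vertices, into sufficiently short arcs. Give $\gamma$ constant speed on each arc. This changes $\delta=\delta(\gamma)$ by a bounded factor. Let $\gamma^*$ be the piecewise geodesic map with the same values at the nodes.

On each arc, for $V\in H^1_0$ with values in $\mathbb R^n$,
$$\Big|\int\langle\gamma',V'\rangle-|\gamma'|^2\langle\gamma,V\rangle\Big|\le C\delta\|V\|_{H^1},$$
and the same integral vanishes for $\gamma^*$. Subtract, take $V=\gamma-\gamma^*$, and use Poincaré's inequality on the short arc. This gives $\|\gamma-\gamma^*\|_{H^1}\le C\delta$.

Since $\gamma^*$ is geodesic on each arc, $0\le\operatorname{Len}\gamma-\operatorname{Len}\gamma^*\le C\delta^2$. Also $\delta(\gamma^*)\le C\delta$. Now $\operatorname{Len}\gamma^*$ is an analytic function of the positions of the nodes. Its gradient is at most $C\delta$, and $\Gamma$ is a critical point. The finite-dimensional Łojasiewicz gradient inequality concludes the proof. $\Box$

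Links of minimal cones have $\delta=0$. So the density is locally constant on the set of minimal cones in $\mathbb R^n$. By compactness,
$$\text{minimal cones in }\mathbb R^n\text{ have finitely many densities below any bound.} \tag{5.4}$$

**Proposition 5.2.** *A film $E$ has a unique blow-up limit $K$ at each point $p\in E$. Moreover, let $E_k\to E$ be the films of a convergent sequence in $\mathcal M$, and let $p_k\to p$ with $\theta_{E_k}(p_k)\ge\Theta:=\theta_E(p)$. Then $r_k^{-1}(E_k-p_k)\to K$ for every sequence $r_k\to0$.*

**Proof.** Translate $p_k$ to $0$, write $\theta(r)=\theta_{E_k}(0,r)$, and set
$$\epsilon(r)=e^{\kappa r}\theta(r)-\Theta+\sqrt r .$$
This function is positive and increasing, and it is as small as we wish for $r$ small and $k$ large. By Theorem 2.4, $r^{-1}E_k$ is then $C^1$ close, in $\{\frac14<|x|<2\}$, to a minimal cone of density $\Theta$. These cones form a compact family. So Lemma 5.1 applies, with uniform constants, to a parametrization $\gamma$ of $r^{-1}E_k\cap\partial B$.

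Put $\delta=\delta(\gamma)$. Choose a Lipschitz field $V\perp\gamma$ with $\|V\|_{H^1}=\delta$, along which the first variation is at most $-\delta^2/2$. For a small fixed $\lambda>0$, consider the surface
$$(s,x)\mapsto s\big(\gamma(x)+\lambda(1-s)V(x)\big),\qquad0\le s\le1 .$$
Its area element is at most
$$s\,(1+\lambda^2|V|^2)\Big(|\gamma'|+\lambda(1-s)\frac{\langle\gamma',V'\rangle}{|\gamma'|}+C\lambda^2|V'|^2\Big).$$
So its area is at most $\frac12\operatorname{Len}\gamma-c\delta^2$. It is a deformation of $r^{-1}E_k\cap\bar B$: map the collar $\{\frac12\le|x|\le1\}$ onto it and the rest to $0$. Hence
$$2\pi\theta(r)\le\operatorname{Len}\gamma-2c\delta^2+Cr. \tag{5.5}$$

Lemma 5.1 and (5.5) give $\epsilon\le C(\delta^{1+\beta}+\sqrt r)$. The coarea inequality gives $\pi r\theta'\ge\operatorname{Len}\gamma-2\pi\theta$, so (5.5) also gives $r\epsilon'\ge c(\delta^2+\sqrt r)$. Therefore
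$$r\epsilon'\ge c\,\epsilon^q,\qquad q=2/(1+\beta)\in(1,2).$$

Fix a small $r_0$ and let $\epsilon_j=\epsilon(2^{-j}r_0)$. Then $\epsilon_j-\epsilon_{j+1}\ge c\epsilon_j^q$, as one sees by treating the case $\epsilon_{j+1}<\epsilon_j/2$ separately. By monotonicity and Cauchy–Schwarz,
$$\int_{E_k\cap B(0,r_0)}\frac{|x^\perp|}{|x|^3}\le C\sum_j(\epsilon_j-\epsilon_{j+1})^{1/2}\le C\sum_j\frac{\epsilon_j-\epsilon_{j+1}}{\epsilon_j^{q/2}}\le C\epsilon(r_0)^{1-q/2}.$$

For $\varphi\in C^1_c(B\setminus\{0\})$, put $\Phi(r)=r^{-2}\int_{E_k}\varphi(x/r)$. Stationarity, tested with the field $\varphi(x/r)\,x$, gives
$$|\Phi'(r)|\le Cr^{-4}\int_{E_k\cap B(0,r)}|x^\perp|+C.$$
So the oscillation of $\Phi$ on $(0,r_0]$ is at most $C(\epsilon(r_0)^{1-q/2}+r_0)$. For the constant sequence $E_k=E$, $p_k=p$, this proves uniqueness. In general, let $k\to\infty$ and then $r_0\to0$. $\Box$

### 5.3 A weight that measures the distance to a film

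For a field $w$ on $K$, set
$$[w]_\sigma^2=\int_{K\cap\{\sigma/2\le|x|\le4\sigma\}}|w|^2/|x|^2.$$

**Lemma 5.3.** *Let $\eta$ be small, depending on $K$ and on a $C^2$ bound for the weights, and let $16\sigma\le\eta$. Let the film $E$ be the $\eta$-graph of $u$ near $S=\{\sigma/4\le|x|\le8\sigma\}\subset U$. There is $\psi\in C_c^\infty(U)$, with $\psi\ge0$ and $\psi=0$ on $E$, that has the following property.*

*Let $E'$ be the $\eta$-graph near $S$ of a field $u'$ that is uniformly close enough to $u$. Suppose that $E$ and $E'$ are stationary near $S$ for the same weight $h$, with $h(0)=1$. Then*
$$[u'-u]_\sigma^2\le\int_{E'}\psi .$$

**Proof.** Cover $E$ near $S$ by small balls in which it has one sheet or three. Extend the sheets smoothly across the triple curves. In each ball take the product of the squared distances to these surfaces, and glue with a partition of unity. It suffices to prove the inequality up to a constant factor for this $\psi$. We rescale so that $\sigma=1$.

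Let $w=u'-u$. Near a ray, we view its three values as one vector-valued function $w(r,y)$. Away from the rays, we read $y$ as $1$.

We first show that
$$\int_{K\cap S}y^4|w|^2\le C\int_{E'}\psi. \tag{5.6}$$
At given $(r,y)$, take the face on which $w$ is largest. The corresponding point of $E'$ is at distance at least $c|w|$ from that sheet of $E$. If $y\ge C_1|w|$, with $C_1$ a large constant, it is also at distance at least $cy$ from the other two extended sheets. So $\psi\ge cy^4|w|^2$ there.

Put $y_1=2C_1|w(r,0)|$. Since $|\partial_yw|\le C\eta$, the condition $y\ge C_1|w|$ holds for $y\ge y_1$, and $|w|$ is comparable to $|w(r,0)|$ on $[0,2y_1]$. So the integral over $[0,y_1]$ is controlled by the one over $[y_1,2y_1]$. This proves (5.6).

Let $\chi$ be a radial cutoff supported in $S$ and equal to $1$ on $\{\frac12\le|x|\le4\}$. Taking $\xi=\chi^6w$ in (5.3) gives
$$\int\chi^6|\nabla w|^2\le C\int\chi^4|w|^2.$$
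For $b>0$, we have the one-dimensional inequality
$$\int_0^b|w|^2\,dy\le Cb^2\int_0^{2b}|\partial_yw|^2\,dy+Cb^{-4}\int_b^{2b}y^4|w|^2\,dy .$$
Use it with $b=\varepsilon\chi(r)$, multiply by $\chi^4$, and note that $\chi^4\le\varepsilon^{-4}y^4$ where $y\ge b$. We get
$$\int\chi^4|w|^2\le C\varepsilon^2\int\chi^4|w|^2+C\varepsilon^{-4}\int_{K\cap S}y^4|w|^2 .$$
Take $\varepsilon$ small and apply (5.6). $\Box$

## 6. Singularities for a generic weight

### 6.1 A force with the wrong response

Let $K$ have positive index. Then $K$ is neither a plane nor a $\mathbb Y$ set, so $a\mapsto a^\perp$ is injective. Choose a unit eigenfield $\phi$ orthogonal to the translations, with eigenvalue $\omega^2$, $0\le\omega<1$. Choose $\nu\in(\omega,1)$ such that $\nu^2$ is not an eigenvalue.

Let $X_\nu$ be the space of compatible normal fields on $K$ with
$$\|w\|_\nu^2=\int_K|x|^{-2\nu}|w|_1^2<\infty,$$
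and define $X_{-\nu}$ in the same way. Compactly supported fields are dense in both. The next lemma is the usual inversion in weighted spaces (compare [LM]).

**Lemma 6.1.** *For each $l\in X_{-\nu}^*$ there is a unique $Gl\in X_\nu$ with $\mathcal B(Gl,\cdot)=l$, and $G$ is bounded.*

**Proof.** Put $s=\log|x|$, expand in eigenfields, conjugate by $e^{\nu s}$ and take the Fourier transform in $s$. On the eigenspace of $\lambda$, the symbol is $\lambda+(\tau-i\nu)^2$. Its modulus is at least $c(1+\lambda+\tau^2)$, because $\nu>0$ and $\nu^2$ is not an eigenvalue. $\Box$

Let $\mathcal D$ be the space of smooth functions that vanish on $K$ and have compact support in $\{1<|x|<2\}$. For any smooth compactly supported $f$ that vanishes on $K$, set $l_f(\xi)=\int_K\langle\nabla f,\xi\rangle$.

**Lemma 6.2.** *Let $K$ be the blow-up limit of a film $E$ at $0$. There is $c_0>0$ and there are functions $f_r$, for small $r>0$, which lie in a finite-dimensional subspace of $\mathcal D$, converge as $r\to0$, and satisfy*
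$$l_{f_r}(Gl_{f_r})\le-c_0,\qquad\int_{r^{-1}E}\nabla f_r=0 .$$

**Proof.** Let $g\ge0$ be a nonzero smooth function supported in $(0,\log2)$. Set $Z=|x|^{-2}g(s)\phi$ and $l(\xi)=\int_K\langle Z,\xi\rangle$. Since $\phi$ is orthogonal to the translations, $\int_KZ=0$. Since $\omega<\nu$,
$$Gl=-\Big(\int_{-\infty}^s\frac{\sinh\omega(s-s')}\omega\,g(s')\,ds'\Big)\phi,$$
where the kernel is $s-s'$ if $\omega=0$. Hence $l(Gl)<0$.

Every smooth normal field with compact support in the open faces and in $\{1<|x|<2\}$ is the gradient on $K$ of a member of $\mathcal D$. Such fields are dense in the $L^2$ normal fields of the annulus. Also, the map $f\mapsto\int_K\nabla f$ sends $\mathcal D$ onto $\mathbb R^n$, because $a\mapsto a^\perp$ is injective.

So we can approximate $Z$ by $\nabla f_0$, with $f_0\in\mathcal D$, $\int_K\nabla f_0=0$ and $l_{f_0}(Gl_{f_0})<0$. Since $r^{-1}E\to K$, adding a combination of $n$ fixed functions, with coefficients tending to $0$, gives $f_r$. $\Box$

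### 6.2 The generic weights

**Lemma 6.3.** *There is a residual set $\mathcal G\subset\mathcal W$ such that each $h_0\in\mathcal G$ has the following properties.*

*$1^\circ$ The set $\partial m(h_0)$ has at most one element.*

*$2^\circ$ Let $D\subset U$ be a closed ball with rational center and radius, and let $\Theta$ be the density of a minimal cone in $\mathbb R^n$. If some film for $h_0$ has a point of density at least $\Theta$ in $D$, then the same holds for every weight near $h_0$.*

**Proof.** For $f\in C^\infty(\mathbb R^n)$ and $j\ge1$, consider the set of weights $h$ for which some $\mu,\mu'\in\partial m(h)$ satisfy $\int f\,d(\mu-\mu')\ge1/j$. This set is closed. At such an $h$, the concave function $t\mapsto m(h+tf)$ is not differentiable at $0$, so the set has empty interior. We remove these sets for all $j$ and a countable dense family of $f$.

The set of weights that have a film with a point of density at least $\Theta$ in $D$ is closed, by Theorem 2.4, $2^\circ$. We remove its boundary, which is nowhere dense. By (5.4) there are countably many pairs $(D,\Theta)$. $\Box$

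**Theorem 6.4.** *If $h_0\in\mathcal G$, every blow-up limit of a film for $h_0$ has index $0$.*

**Proof.** Let $E$ be the film of $(h_0,\mu_0)\in\mathcal M$. Suppose that its blow-up limit $K$ at some point has positive index. We may assume that this point is $0$ and that $h_0(0)=1$. Set $\Theta=\Theta(K)>3/2$. By Proposition 5.2 and Theorem 2.4, $4^\circ$, there is a closed rational ball $D\ni0$ in which all other points of $E$ have density at most $3/2$.

We choose small parameters in the order $\lambda,\eta,\rho,r,t$. The constants $C$ below depend on none of them.

**Step 1: the perturbation.** Given $\eta$, choose $\rho\le\eta/32$ so that $E$ is the $\eta/2$-graph of a field $u$ over $K\cap B(0,32\rho)\setminus\{0\}$. Put $\sigma=\lambda\rho$, with $\lambda\le1/4$.

Let $\psi$ be $N^{-2}$ times the sum of the functions given by Lemma 5.3 at the scales $\rho$ and $\sigma$. We take $N$ so large that $\|\psi\|_{C^2}\le1$ and $h=h_0+\psi$ lies in the open neighborhood of Lemma 6.3, $2^\circ$. Since $\psi$ vanishes to second order on $E$, the set $E$ is stationary for $h$.

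For $r$ much smaller than $\sigma$, set
$$f(x)=r^{-1}f_r(x/r),\qquad l=l_f,\qquad h_t=h+tf .$$
By scaling, $Gl=(Gl_{f_r})(\cdot/r)$, and
$$l(Gl)\le-c_0,\qquad\int_E\nabla f=0,\qquad\|Gl\|_\nu\le Cr^{-\nu},\qquad|l(\xi)|\le Cr^\nu\|\xi\|_\nu. \tag{6.1}$$
The fields $Gl_{f_r}$ converge in $X_\nu$, so their tails are uniformly small. Hence, for $r$ small,
$$[Gl]_\sigma\le\eta(\sigma/r)^\nu. \tag{6.2}$$

For small $t>0$ there is $(h_t,\mu_t)\in\mathcal M$ whose film $E_t$ has a point $a=a_t\in D$ of density at least $\Theta$. Put $T^2=\int_{E_t}\psi$. By (2.1),
$$\int h_t\,d\mu_t\le\int h_t\,d\mu_0,\qquad\int h_0\,d\mu_t\ge\int h_0\,d\mu_0.$$
Subtracting gives
$$T^2+t\Big(\int_{E_t}f-\int_Ef\Big)\le0. \tag{6.3}$$
The same two inequalities show that every limit of $\mu_t$ as $t\to0$ belongs to $\partial m(h_0)=\{\mu_0\}$. So $E_t\to E$, and $a\to0$ by upper semicontinuity.

By Proposition 5.2 and Theorem 2.4, $4^\circ$, for $t$ small the set $E_t-a$ is the $\eta$-graph of a field $u_t$ over the whole of $K\cap B(0,16\rho)\setminus\{0\}$. This is where the persistence of the singularity is used. Set $w=u_t-u$.

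**Step 2: the equation for $w$.** We have $\delta\mathcal A_h(u)=0$ and $\delta\mathcal A_{h_t(a+\cdot)}(u_t)=0$. Assume $|a|\le\eta r$. Since $f=0$ on $K$, every field $u'$ with $|u'|_1\le\eta$ satisfies
$$\big|\delta\mathcal A_{f(a+\cdot)}(u')[\xi]-l(\xi)\big|\le\frac{C\eta}r\int_{\{r/2\le|x|\le3r\}}|\bar\xi|_1 . \tag{6.4}$$
With (5.3) we obtain
$$|\mathcal B(w,\xi)+t\,l(\xi)|\le C\int\big(\eta|\bar w|_1+|a|\big)|\bar\xi|_1+\frac{C\eta t}r\int_{\{r/2\le|x|\le3r\}}|\bar\xi|_1 . \tag{6.5}$$
Testing with $w$ times the square of a radial cutoff at scale $\rho$ gives
$$\int_{\{\rho\le|x|\le2\rho\}}|w|_1^2\le C([w]_\rho+|a|)^2.$$

Let $\chi$ be a radial cutoff equal to $1$ on $B(0,\rho)$ and supported in $B(0,2\rho)$. Since $|w|_1\le2\eta$ and $\nu<1$, we have $\chi w\in X_\nu$. Put
$$R=\|\chi w+tGl\|_\nu.$$
Apply (6.5) to $\chi\xi$. The difference $\mathcal B(\chi w,\xi)-\mathcal B(w,\chi\xi)$ involves only $\{\rho\le|x|\le2\rho\}$. So Lemma 6.1 gives
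$$R\le C\eta\|\chi w\|_\nu+C\eta tr^{-\nu}+C\rho^{-\nu}([w]_\rho+|a|).$$
By (6.1), $\|\chi w\|_\nu\le R+Ctr^{-\nu}$. Hence, for $\eta$ small,
$$R\le C\eta tr^{-\nu}+C\rho^{-\nu}([w]_\rho+|a|). \tag{6.6}$$

**Step 3: control of $[w]_\rho$ and $a$.** For $t$ small, $E_t$ itself is the $\eta$-graph of a field $\hat u_t$ near $\{\sigma/4\le|x|\le8\rho\}$, where $h_t=h$. Lemma 5.3 gives
$$[\hat u_t-u]_\rho\le NT,\qquad[\hat u_t-u]_\sigma\le NT.$$
Translation by $a$ replaces $g_e$ in (5.2) by $a^\perp+g_e(\cdot-a+a^\perp)$, and $g_e$ is $C\eta$-Lipschitz. So (5.1) and (5.2) give $|\hat u_t-u_t-a^\perp|\le C\eta|a|$. Since $|a|\le C[a^\perp]_\sigma$, we get, for $\eta$ small,
$$[w]_\rho\le NT+C|a|,\qquad|a|\le C(NT+[w]_\sigma).$$

By (6.2) and (6.6),
$$[w]_\sigma\le C\sigma^\nu R+t[Gl]_\sigma\le C\eta t(\rho/r)^\nu+C\lambda^\nu(NT+|a|).$$
We fix $\lambda$ so small that the last term in $|a|$ can be absorbed. Then
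$$|a|\le C\big(NT+\eta t(\rho/r)^\nu\big),\qquad r^\nu R\le C\eta t+C(r/\rho)^\nu NT. \tag{6.7}$$

**Step 4: the contradiction.** We have
$$\int_{E_t}f-\int_Ef=\big(\mathcal A_{f(a+\cdot)}(u_t)-\mathcal A_{f(a+\cdot)}(u)\big)+\int_E\big(f(a+\cdot)-f\big).$$
Since $\int_E\nabla f=0$, the last term is $O(|a|^2)$. By (6.7), its absolute value is at most $C'(T^2+t^2)$, where $C'$ does not depend on $t$.

By (6.4) and (6.1), the first term is at least
$$l(w)-C\eta r^\nu\|\chi w\|_\nu\ge c_0t-Cr^\nu R-C\eta t .$$
Now (6.3) and (6.7) give
$$0\ge T^2+(c_0-C\eta)t^2-C(r/\rho)^\nu N\,tT-C't(T^2+t^2).$$
Choose $\eta$ with $C\eta\le c_0/4$, and then $r$ with $C(r/\rho)^\nu N\le\sqrt{c_0}/2$. The right-hand side is then at least
$$\tfrac34T^2+\tfrac12c_0t^2-C't(T^2+t^2),$$
which is positive for small $t>0$. This is a contradiction. $\Box$

**Proof of Theorem 1.1.** Let $h\in\mathcal G$. The support in $U$ of a minimizer is a film. Its blow-up limits are unique by Proposition 5.2, and have index $0$ by Theorem 6.4. Corollary 4.3 gives $2^\circ$ and $3^\circ$.

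There are finitely many homeomorphism types of links with at most $N_0$ edges and circles. Finally, each of these cones is isometric to a minimal cone in $\mathbb R^{N_0}$ of density at most $N_0$, so (5.4) leaves finitely many densities. $\Box$
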